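\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{cleveref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Sharp entropy bounds for nearly circular planetary systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Newtonian problem of a star and $n\geq3$ planets is chaotic in every neighborhood of every system of distinct, prograde, coplanar circular orbits, once the planetary masses are small. If these masses are of order $\mu$, the topological entropy of the motions that stay forever in the neighborhood is of exact order $\sqrt{\mu}$. The mass ratios and the radii are arbitrary, and the equations are neither restricted nor averaged. The chaos is generated where two mean motion resonances cross. To pass from the averaged system to the full one, we prove an entropy criterion for reversible flows that requires no hyperbolicity. It bounds the entropy from below in terms of the number of well-conditioned symmetric periodic orbits of a single period.
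\end{abstract}

\section{Introduction}

We ask whether light planets on nearly circular, nearly coplanar orbits can move chaotically for all time, and at what rate. Consider a star of mass $1$ and $n$ planets of masses $\mu m_1,\ldots,\mu m_n$. With heliocentric positions $r_j\in\R^3$ and barycentric momenta $\mu p_j$, Newton's equations are generated by
\begin{equation}\label{eq:H}
H_\mu=H_0+\mu F,\qquad
H_0=\sum_{j=1}^n\left(\frac{|p_j|^2}{2m_j}-\frac{m_j}{|r_j|}\right),\qquad
F=\frac12\Bigl|\sum_{j=1}^np_j\Bigr|^2-\sum_{i<j}\frac{m_im_j}{|r_i-r_j|}.
\end{equation}
Fix radii $0<a_1^0<\cdots<a_n^0$ and an oriented reference plane. Let $\mathcal D_\delta$ be the set of states whose Keplerian ellipses for $H_0$ have semimajor axes satisfying $|a_j-a_j^0|\leq\delta$, and eccentricities and inclinations at most $\delta$. For small $\delta$, this set is compact and the ellipses are disjoint. Let $\Sigma_{\mu,\delta}$ be the compact invariant set of states whose orbits lie in $\mathcal D_\delta$ for all $t\in\R$. We write $\htop(\Sigma)$ for the topological entropy of a flow on a compact invariant set $\Sigma$.

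\begin{theorem}\label{thm:main}
Let $n\geq3$, $m_1,\ldots,m_n>0$, and $0<a_1^0<\cdots<a_n^0$. For every sufficiently small $\delta>0$, there exist $c,C,\mu_0>0$ such that
\begin{equation}\label{eq:main}
c\sqrt\mu\leq\htop(\Sigma_{\mu,\delta})\leq C\sqrt\mu,\qquad 0<\mu\leq\mu_0.
\end{equation}
The lower bound holds already on a compact invariant set of coplanar motions.
\end{theorem}

This is the regime of the Laplace--Lagrange theory and of Arnold's theorem, which provides a set of positive measure of quasi-periodic motions \cite{Arnold,Fejoz,CP}. It is also the regime in which Herman posed the problem of planetary instability \cite{Herman}. Chaotic motions have been expected there since Poincar\'e \cite{Poincare}, and computations show them in the Solar System \cite{Laskar,SW}. They are usually explained by interacting resonances \cite{Chirikov,MH}. In particular, Rath, Hadden and Lithwick \cite{RHL} locate chaos in three-planet systems at crossings of two-body resonances, using a perturbed pendulum model and numerical integration. Our invariant sets lie at such crossings.

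Rigorous constructions of chaos in the full problem have concerned other regimes. Symbolic dynamics is known near parabolic motions \cite{Alekseev,Moser}, near triple collision \cite{Moeckel}, and for orbits with close encounters \cite{Bolotin}. Guardia, Mart\'in, Paradela and Seara \cite{GMPS} obtain hyperbolic sets and positive entropy for any three masses that are not all equal, with one body on a nearly parabolic orbit. Closer to our setting, F\'ejoz and Guardia \cite{FG} find a horseshoe in the averaged spatial three-body problem. Clarke, F\'ejoz and Guardia \cite{CFG} realize arbitrary finite itineraries in the full planetary four-body problem. Both works use widely separated, strongly inclined orbits, and their infinite itineraries concern the secular approximation. For stochastic behavior along resonances of the restricted problem, see \cite{GKMR}. We know of no earlier proof of positive entropy in the setting of \Cref{thm:main}, and of no determination of its order.

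The main difficulty is the large number of neutral directions. After reduction by rotations, the planar phase space has dimension $4n-2$, and the horseshoe of the averaged system supplies only two hyperbolic directions. The terms neglected in averaging may slowly move the remaining variables out of the resonance. Shadowing then gives long finite itineraries, which do not by themselves imply positive entropy. Earlier results with neutral directions use transversality and torsion at a homoclinic torus \cite{CG}, or a transverse symmetric homoclinic tangle of a normally hyperbolic family of periodic orbits \cite{HLT}.

Our criterion, \Cref{prop:criterion}, needs no information on the neglected terms beyond their size and symmetry. Among exponentially many periodic orbits of one period, many have almost the same endpoints and almost the same linearized boundary data. These can be concatenated in any order and corrected to exact periodic orbits of a longer period. The procedure is repeated indefinitely with a summable loss of entropy. Concatenation of blocks with a summable loss is familiar from symbolic dynamics \cite{Grillenberger}, and the use of reversibility to exclude drift is familiar from KAM theory \cite{Moser,Sevryuk}. The criterion may be compared with Katok's construction of horseshoes \cite{Katok}, which requires nonzero Lyapunov exponents.

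\Cref{sec:frame} introduces the coordinates and two sign properties of the perturbation. \Cref{sec:criterion} proves the entropy criterion, and \Cref{sec:resonance} constructs periodic orbits of the averaged system. \Cref{sec:proof} proves the lower bound in \eqref{eq:main}, and \Cref{sec:sharp} proves the upper bound.

\section{Analytic framework}\label{sec:frame}

Coplanar motions form an invariant manifold, and until \Cref{sec:sharp} we take $r_j,p_j\in\mathbb C$. Let $\lambda_j$, $e_j$, $\varpi_j$ be the mean longitude, eccentricity, and longitude of perihelion. The Poincar\'e variables are $\lambda\in\T^n=(\R/2\pi\Z)^n$ and
\begin{equation*}
\Lambda_j=m_j\sqrt{a_j},\qquad z_j=\Bigl(\Lambda_j\bigl(1-(1-e_j^2)^{1/2}\bigr)\Bigr)^{1/2}\ee^{\ii\varpi_j}.
\end{equation*}
The function $F$ is real-analytic in these variables near $z=0$, and
\begin{equation}\label{eq:ham}
\dot\lambda=\partial_\Lambda H_\mu,\qquad \dot\Lambda=-\partial_\lambda H_\mu,\qquad \dot z=-\ii\partial_{\bar z}H_\mu,\qquad H_0=-\sum_j\frac{m_j^3}{2\Lambda_j^2}.
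\end{equation}
The mean motions are $\omega_j=\partial_{\Lambda_j}H_0=a_j^{-3/2}$. The Hessian of $H_0$ is $-B$, where $B=\operatorname{diag}(3m_j^{-1}a_j^{-2})$. Rotations and reflection give
\begin{equation}\label{eq:sym}
F(\Lambda,\lambda+(\theta,\ldots,\theta),\ee^{\ii\theta}z)=F(\Lambda,\lambda,z)=F(\Lambda,-\lambda,\bar z),
\end{equation}
and the angular momentum $\mathcal C=\sum_j\Lambda_j-|z|^2$ is conserved.

Write $F=\sum_{k\in\Z^n}F_k(\Lambda,z)\ee^{\ii k\cdot\lambda}$. Each term of $F$ involves at most two planets, so $F_k=0$ if $k$ has more than two nonzero entries. By \eqref{eq:sym}, a monomial $z^\alpha\bar z^\beta$ occurs in $F_k$ only if $|\alpha|-|\beta|=-\sum_jk_j$. Thus $F_k=O(|z|^q)$, where $q=|\sum_jk_j|$ is the \emph{order} of $k$.

The Laplace--Lagrange formula \cite[Chapter 7]{MD} states that $F_0(\Lambda,z)=F_0(\Lambda,0)-\langle Sz,z\rangle+O(|z|^4)$, where $S=S(a)$ is the real symmetric matrix given by
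\begin{equation}\label{eq:LL}
\langle Sz,z\rangle=\sum_{i<j}\frac{m_im_ja_i}{4a_j^2}\left[b^{(1)}_{3/2}\Bigl(\frac{a_i}{a_j}\Bigr)\left(\frac{|z_i|^2}{\Lambda_i}+\frac{|z_j|^2}{\Lambda_j}\right)-2b^{(2)}_{3/2}\Bigl(\frac{a_i}{a_j}\Bigr)\frac{\Re (z_i\bar z_j)}{\sqrt{\Lambda_i\Lambda_j}}\right].
\end{equation}
The Laplace coefficients are analytic on $(-1,1)$ and satisfy $0<b^{(2)}_{3/2}<b^{(1)}_{3/2}$ on $(0,1)$. Hence, for $n\geq2$, the matrix $S$ is positive definite and has negative off-diagonal entries.

\begin{lemma}\label{lem:mode}
Let $n\geq3$. For $a$ in an open dense subset of $\{0<a_1<\cdots<a_n\}$, the spectrum of $S$ is simple. For each such $a$, there are a real unit eigenvector $v$ and distinct indices $i,j,l$ with $v_iv_j<0$ and $v_jv_l<0$.
\end{lemma}

\begin{proof}
The discriminant of $S$ is analytic on a connected set, so it suffices to find one $a$ with simple spectrum. For two planets the spectrum is simple, since $S_{12}\neq0$. As $a_n\to\infty$, the matrix $S$ tends to the direct sum of the positive definite matrix of the first $n-1$ planets and $0$. Induction proves the first claim.

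By the Perron--Frobenius theorem, one eigenvector has positive entries. The other $n-1$ are orthogonal to it, so each has entries of both signs. Suppose that each of them has exactly two nonzero entries. Two such vectors with the same support would be proportional, and two whose supports share exactly one index would not be orthogonal. The supports are therefore disjoint, and $2(n-1)\leq n$, a contradiction. Hence some eigenvector has three nonzero entries that do not all have the same sign.
\end{proof}

No high-order resonance vanishes at leading order on a pair of anti-aligned ellipses.

\begin{lemma}\label{lem:sign}
Let $i<j$, and let $k\in\Z^n$ have entries $k_i=k'$, $k_j=-k''$, and zero otherwise, where $2\leq k'<k''$. Put $q=k''-k'$. Then
\begin{equation*}
F_k=\mathcal P_k(z)+O(|z|^{q+2}),\qquad \mathcal P_k(z)=-\sum_{p=0}^q\gamma_p(-z_i)^pz_j^{q-p},\qquad \gamma_p>0.
\end{equation*}
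In particular, $\mathcal P_k(v)\neq0$ if $v$ is real and $v_iv_j<0$.
\end{lemma}

\begin{proof}
By the selection rule above, $\mathcal P_k$ is obtained by treating $z,\bar z$ as independent variables and setting $\bar z=0$. For one planet with eccentric anomaly $\psi$, let $u=\frac e2\ee^{-\ii\psi}$ and $\varsigma=\frac12(1+\sqrt{1-4u\bar u})$. Kepler's equation and the position take the form
\begin{equation*}
u\,\ee^{\bar u-u}=\tfrac e2\ee^{\ii(\varpi-\lambda)},\qquad r=a\,\ee^{\ii\lambda+\bar u-u}\,\frac{(\varsigma-u)^2}{\varsigma}.
\end{equation*}
At $\bar z=0$ we have $\bar u=0$, and hence
\begin{equation*}
u\ee^{-u}=\zeta:=\frac{z\ee^{-\ii\lambda}}{\sqrt{2\Lambda}},\qquad r=a\ee^{\ii\lambda-u}(1-u)^2,\qquad \bar r=a\ee^{-\ii\lambda+u}.
\end{equation*}
The momentum $p_i=m_i\omega_i\partial_{\lambda_i}r_i$ and its conjugate then contain only harmonics $\ee^{\ii h\lambda_i}$ with $h\leq1$. Since $k'\geq2$, the kinetic part of $F$ does not contribute to $\mathcal P_k$.

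With $c_l=4^{-l}\binom{2l}{l}$ and $s=l-l'$, the binomial series gives, for small $z$,
\begin{equation*}
\frac1{|r_i-r_j|}=\frac1{a_j}\sum_{l,l'\geq0}c_lc_{l'}\Bigl(\frac{a_i}{a_j}\Bigr)^{l+l'}\ee^{\ii s(\lambda_i-\lambda_j)}\,\ee^{-su_i}(1-u_i)^{2l}\,\ee^{su_j}(1-u_j)^{-2l-1}.
\end{equation*}
The monomial $\zeta_i^p\zeta_j^{q-p}$ contributes to the harmonic $k$ exactly when $s=k'+p$. Lagrange inversion reads $[\zeta^p]f(u)=[u^p]f(u)\ee^{pu}(1-u)$, where brackets denote Taylor coefficients. Thus the coefficient of this monomial is a sum, with positive weights, of the numbers
\begin{equation*}
[u^p]\bigl(\ee^{-k'u}(1-u)^{2l+1}\bigr)\cdot[u^{q-p}]\bigl(\ee^{k''u}(1-u)^{-2l}\bigr).
\end{equation*}
The first factor is nonzero with sign $(-1)^p$, and the second is positive.
\end{proof}

\section{Symmetric orbits and an entropy criterion}\label{sec:criterion}

This section is independent of the planetary problem. Let $M=\T^{d_1}\times\R^{d-d_1}$, and let $R$ be a diagonal matrix with $d/2$ entries $1$ and $d/2$ entries $-1$. Let $X$ be a $C^2$ vector field on an $R$-invariant open subset of $M$. We assume that $X$ is \emph{reversible}, that is, $X(Rx)=-RX(x)$.

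A \emph{symmetric loop of half-period $T$} is a $2T$-periodic, piecewise $C^1$ curve $y$ with $y(-t)=Ry(t)$. It is a \emph{symmetric orbit} if it is a solution of $y'=X(y)$. Piecewise $C^1$ functions may have finitely many jumps per period, which are small when the target is $M$. Values at the jump points are ignored. Derivatives are understood as measures, so that jumps contribute atoms. We write $\|\cdot\|_1$ for the total variation of a measure on a half-open interval of length $2T$.

An $\R^d$-valued function or measure is \emph{even} if $\xi(-t)=R\xi(t)$ and \emph{odd} if $\xi(-t)=-R\xi(t)$. A piecewise $C^1$ function $\xi$ is \emph{admissible} if it is even and $2T$-periodic, or if it is antiperiodic, $\xi(t+2T)=-\xi(t)$. No parity is imposed in the second case. Put $\cL_y\xi=\xi'-DX(y)\xi$. We call $y$ \emph{$K$-regular} if
\begin{equation}\label{eq:regular}
\|\xi\|_\infty\leq K\|\cL_y\xi\|_1\qquad\text{for every admissible }\xi.
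\end{equation}
This condition allows elliptic multipliers, and it allows the multiplier $1$ in the presence of twist.

\begin{proposition}\label{prop:criterion}
There exists $C_d>0$, depending only on $d$, with the following property. Let $\Gamma,T\geq1$ and $K\geq\max\{2,\Gamma,T\}$. Let $\mathcal Q\subset M$ be compact with diameter at most $\Gamma$. Suppose that $X$ is defined, with $|DX|,|D^2X|\leq\Gamma$, on the closed $\Gamma^{-1}$-neighborhood $\mathcal Q'$ of $\mathcal Q$. If $\mathcal Q$ contains $\mathcal N$ distinct $K$-regular symmetric orbits of half-period $T$, then $\mathcal Q'$ contains a compact invariant set $\Sigma$ with
\begin{equation*}
\htop(\Sigma)\geq\frac{\log\mathcal N-C_d\log K}{T}.
\end{equation*}
\end{proposition}

\begin{remark}\label{rem:solve}
The estimate \eqref{eq:regular} implies solvability. Let $f$ be the sum of a piecewise continuous function and finitely many atoms per period. If $f$ is antiperiodic, an antiperiodic solution of $\cL_y\xi=f$ is determined by $d$ linear equations for $\xi(0+)\in\R^d$. If $f$ is odd and periodic, an even periodic solution is determined by equating its jumps $(\Id-R)\xi(0+)$ and $(R-\Id)\xi(T-)$ with the atoms of $f$ at $0$ and $T$. These vectors lie in $\ker(\Id+R)$, so there are again $d$ equations. In both cases \eqref{eq:regular} gives uniqueness, and hence existence.
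\end{remark}

A regular loop with a small residual lies near a regular orbit.

\begin{lemma}\label{lem:newton}
Let $J$ be an invertible matrix, and let $y$ be a symmetric loop of half-period $T$ such that $\|\xi\|_\infty\leq K\|J\cL_y\xi\|_1$ for every admissible $\xi$. Suppose that $\|J(y'-X(y))\|_1\leq\eta$, that $|JD^2X|\leq\Gamma$ within distance $2K\eta$ of the range of $y$, and that $8\Gamma K^2T\eta\leq1$. Then there is a symmetric orbit $x$ of half-period $T$ with $\|x-y\|_\infty\leq2K\eta$. Moreover, $\|\xi\|_\infty\leq2K\|J\cL_x\xi\|_1$ for every admissible $\xi$.
\end{lemma}

\begin{proof}
For even periodic $\xi$, the curve $y+\xi$ is an orbit if and only if
\begin{equation*}
\cL_y\xi=X(y)-y'+\bigl(X(y+\xi)-X(y)-DX(y)\xi\bigr).
\end{equation*}
The right-hand side is odd, so \Cref{rem:solve} turns this into a fixed point problem. On the ball $\|\xi\|_\infty\leq2K\eta$, the resulting map is bounded by $K\eta+K\Gamma T(2K\eta)^2\leq2K\eta$. Its Lipschitz constant is at most $4\Gamma K^2T\eta\leq\frac12$, and this gives $x$. The last assertion follows from $K\|J(\cL_x-\cL_y)\xi\|_1\leq\frac12\|\xi\|_\infty$.
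\end{proof}

A multiple cover of a regular orbit may be degenerate, but one of $d+1$ prime covers is always regular.

\begin{lemma}\label{lem:cover}
Let $\Pi$ be a set of $d+1$ odd primes, and let $x$ be a $K$-regular symmetric orbit of half-period $T$, with $K\geq1$. For some $m\in\Pi$, the orbit $x$ is $CK^{d+1}$-regular as an orbit of half-period $mT$. Here $C$ depends only on $d$ and $\Pi$.
\end{lemma}

\begin{proof}
By \eqref{eq:regular}, $-1$ is not a multiplier of $x$. Hence $\cL_x$ has a fundamental matrix $\Xi$ on $[0,2T]$ with $\Xi(0)+\Xi(2T)=\Id$. The antiperiodic extension of $\Xi c$ has the single jump $c$ per period, so $\|\Xi\|_\infty\leq K$. The polynomial
\begin{equation*}
\Delta(\zeta)=\det\bigl(\Xi(2T)-\zeta\,\Xi(0)\bigr)
\end{equation*}
has degree at most $d$, and $\Delta(-1)=1$.

The sets $\mathcal Z_m=\{\zeta:\zeta^{2m}=1,\ \zeta\neq\pm1\}$, $m\in\Pi$, are pairwise disjoint. Choose $c_0>0$ such that their mutual distances exceed $2c_0$. Some $\mathcal Z_m$ is then at distance at least $c_0$ from all roots $\zeta_h$ of $\Delta$. Since $|1+\zeta_h|\leq2+|\zeta-\zeta_h|$ for $|\zeta|=1$,
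\begin{equation*}
|\Delta(\zeta)|=\prod_h\frac{|\zeta-\zeta_h|}{|1+\zeta_h|}\geq\left(\frac{c_0}{2+c_0}\right)^d,\qquad\zeta\in\mathcal Z_m.
\end{equation*}

Let $\xi$ be complex-valued with $\xi(t+2T)=\zeta\xi(t)$, $\zeta\in\mathcal Z_m$, and put $r=\|\cL_x\xi\|_1$. Let $\xi^0$ be the antiperiodic function for which $\cL_x\xi^0$ equals $\cL_x\xi$ on $(0,2T)$ and has no atom at $0$. Then $\|\xi^0\|_\infty\leq CKr$, and $\xi=\xi^0+\Xi c$ on $(0,2T)$. The jump of $\xi$ at $2T$ is at most $r$, so $|(\Xi(2T)-\zeta\Xi(0))c|\leq CKr$. Cramer's rule gives $|c|\leq CK^dr$, and therefore
\begin{equation}\label{eq:bloch}
\|\xi\|_\infty\leq CK^{d+1}\|\cL_x\xi\|_1.
\end{equation}

Now let $\xi$ be admissible for the half-period $mT$. Decompose
\begin{equation*}
\xi=\sum_{\zeta^{2m}=1}\xi_\zeta,\qquad\xi_\zeta(t)=\frac1{2m}\sum_{j=0}^{2m-1}\zeta^{-j}\xi(t+2jT).
\end{equation*}
The component $\xi_1$ is even if $\xi$ is even and periodic, and it vanishes if $\xi$ is antiperiodic. Thus \eqref{eq:regular} applies to $\xi_{\pm1}$, and \eqref{eq:bloch} applies to the other components. Since $\cL_x$ commutes with the decomposition, summation proves the lemma.
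\end{proof}

For each symmetric orbit $x$ of half-period $T$, fix a fundamental matrix $Z_x$ of $\cL_x$ on $[0,T]$, normalized by
\begin{equation}\label{eq:normal}
|Z_x(0)c|^2+|Z_x(T)c|^2=|c|^2,\qquad c\in\R^d.
\end{equation}
The \emph{signature} of $x$ is $(x(0),x(T),Z_x(0),Z_x(T))$. We compare signatures by the largest distance between corresponding entries, using the operator norm for matrices. Orbits with close signatures can replace each other in a cover, however far apart they are in the interior of $[0,T]$.

\begin{lemma}\label{lem:glue}
Let $x,x_0,\ldots,x_{m-1}$ be $K$-regular symmetric orbits of half-period $T$, whose signatures lie within $\eta$ of that of $x$. Suppose that $x$ is $K'$-regular for the half-period $mT$, where $K,K'\geq1$ and $16mK'\eta\leq1$. Define a $2mT$-periodic curve by
\begin{equation*}
y(t)=x_j(t),\qquad jT<|t|<(j+1)T,\quad0\leq j<m.
\end{equation*}
Then $y$ is a $49mK^2K'$-regular symmetric loop of half-period $mT$, and $\|y'-X(y)\|_1\leq4m\eta$.
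\end{lemma}

\begin{proof}
The symmetry is inherited from the $x_j$. The residual consists of at most $2m$ jumps, each of size at most $2\eta$.

Let $I_j=(jT,(j+1)T)$. Extend the indexing by $x_{-1-j}=x_j=x_{j+2m}$, so that $y=x_j$ on $I_j$ for all $j\in\Z$. Extend $Z_x$ and each $Z_{x_j}$ to even $2T$-periodic matrix functions. By reversibility, they are fundamental matrices on every interval $I_h$. Applying \eqref{eq:regular} to the antiperiodic extension of $\mathbf 1_{(0,T)}Z_{x_j}c$ and using \eqref{eq:normal}, we obtain $\|Z_{x_j}\|_\infty\leq2K$.

Let $\xi$ be admissible for $y$, and put $r=\|\cL_y\xi\|_1$. Solve the antiperiodic problem for $x_j$ with source $\mathbf 1_{I_j}\cL_y\xi$, extended antiperiodically. This gives
\begin{equation*}
\xi=\xi^0_j+Z_{x_j}c_j\quad\text{on }I_j,\qquad\|\xi^0_j\|_\infty\leq Kr.
\end{equation*}
We make this choice for $0\leq j<m$ in the even case and for $0\leq j<2m$ in the antiperiodic case, and extend it by the symmetries of $\xi$. The function equal to $Z_xc_j$ on each $I_j$, which we call $\widetilde\xi$, is then admissible for the half-period $mT$.

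Put $\bar c=\max_j|c_j|$. The measure $\cL_x\widetilde\xi$ consists of the jumps of $\widetilde\xi$ on $T\Z$. Comparison with the jumps of $\xi$ bounds each of them by $r+2Kr+2\eta\bar c$. By \eqref{eq:normal} and the regularity of the cover,
\begin{equation*}
\bar c\leq2\|\widetilde\xi\|_\infty\leq4mK'(3Kr+2\eta\bar c).
\end{equation*}
Hence $\bar c\leq24mKK'r$, and $\|\xi\|_\infty\leq Kr+2K\bar c\leq49mK^2K'r$.
\end{proof}

\begin{proof}[Proof of \Cref{prop:criterion}]
Let $\Pi$ consist of the first $d+1$ primes greater than $2(d+4)$. All constants in this proof depend only on $d$. Replacing $K$ by a fixed power, we may assume that it exceeds any such constant.

Distinct orbits $x,\widetilde x$ of the given family have uniform distance at least $K^{-3}$. Otherwise $\xi=\widetilde x-x$ would be a small, nonzero, even periodic function, and Taylor's formula with \eqref{eq:regular} would give $\|\xi\|_\infty\leq K\Gamma T\|\xi\|_\infty^2<\|\xi\|_\infty$.

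Put $K_0=K$ and $K_{s+1}=K_s^{d+4}$. Starting with the given family, we construct families $\mathcal F_s$ of $K_s$-regular symmetric orbits of half-period $T_s\leq K_s$. With $d_s=\sum_{h<s}K_h^{-5}\leq\frac14K^{-3}$, the members of $\mathcal F_s$ will stay within $d_s$ of $\mathcal Q$ and have mutual uniform distances at least $K^{-3}-2d_s$.

Suppose that $\mathcal F_s$ has been constructed, and let $\eta=K_s^{-2d-9}$. The signatures lie in a set of diameter at most $CK_s$ in a space of dimension $2d+2d^2$. Hence there is a nonempty $\mathcal F_s'\subseteq\mathcal F_s$, with $\#\mathcal F_s'\geq K_s^{-C}\#\mathcal F_s$, whose signatures are within $\eta$ of each other. Choose $x\in\mathcal F_s'$, let $m\in\Pi$ be given by \Cref{lem:cover}, and put $T_{s+1}=mT_s\leq K_{s+1}$.

By \Cref{lem:glue}, every $m$-tuple from $\mathcal F_s'$ gives a $CK_s^{d+3}$-regular loop with residual at most $C\eta$. Since
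\begin{equation*}
C\,\Gamma K_s^{2d+6}T_{s+1}\eta\leq C'K_s^{-1}\leq1,
\end{equation*}
\Cref{lem:newton} with $J=\Id$ corrects this loop to a $K_{s+1}$-regular orbit. The correction is at most $CK_s^{d+3}\eta\leq K_s^{-5}$. These orbits form $\mathcal F_{s+1}$. By symmetry, the uniform distance between two members of $\mathcal F_s$ is attained on every interval $[jT_s,(j+1)T_s]$. Different tuples therefore give orbits at distance at least $K^{-3}-2d_{s+1}$, which closes the induction.

We have $\#\mathcal F_{s+1}=(\#\mathcal F_s')^m$ and $m>2(d+4)$. Consequently,
\begin{equation*}
\frac{\log\#\mathcal F_{s+1}}{T_{s+1}}\geq\frac{\log\#\mathcal F_s}{T_s}-C\frac{\log K_s}{T_s},\qquad\frac{\log K_s}{T_s}\leq2^{-s}\frac{\log K}{T}.
\end{equation*}
Let $\Sigma\subset\mathcal Q'$ be the closure of the union of all orbits in all the families. It is compact and invariant. The initial points of $\mathcal F_s$ form a $(T_s,\frac12K^{-3})$-separated subset of $\Sigma$, and $T_s\to\infty$. Summing the losses proves the proposition.
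\end{proof}

\section{Double resonance and averaged dynamics}\label{sec:resonance}

\subsection{Choice of the resonance and averaging}

By \Cref{lem:mode}, there is an open set of vectors $a$, within $\delta/2$ of $a^0$, on which $S$ has a simple eigenvalue $g$ whose real unit eigenvector satisfies $v_iv_j<0$ and $v_jv_l<0$. We choose $a^*$ in this set such that $(\omega_h)_{h\neq i,l}\in\R^{n-2}$ is Diophantine and
\begin{equation*}
\frac{\omega_i}{\omega_j}=\frac{N_1'}{N_1},\qquad\frac{\omega_l}{\omega_j}=\frac{N_2'}{N_2},
\end{equation*}
where $N_1,N_1',N_2,N_2'$ are distinct primes. By the prime number theorem, we may take $N_1$ arbitrarily large, and then $N_2$ arbitrarily large. From now on $\omega,B,S,g,v$ are evaluated at $a^*$, and $\Lambda^*$ denotes the corresponding actions.

Let $\mathcal M=\{k\in\Z^n:k\cdot\omega=0\}$. Every $k\in\mathcal M$ is supported on $\{i,j,l\}$, with $N_1\mid k_i$ and $N_2\mid k_l$. Hence $\mathcal M=\Z k^1\oplus\Z k^2$, where $k^1$ and $k^2$ are the primitive resonant vectors supported on $\{i,j\}$ and $\{j,l\}$. We fix their signs so that \Cref{lem:sign} applies to them. Let $k^3$ be a primitive resonant vector supported on $\{i,l\}$. The three orders are
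\begin{equation*}
q_1=|N_1-N_1'|\simeq N_1,\qquad q_2=|N_2-N_2'|\simeq N_2,\qquad q_3=|N_1'N_2-N_1N_2'|\simeq N_1N_2,
\end{equation*}
so we may assume $3\leq q_1<q_2<q_3$.

Let $\kk$ be the $2\times n$ matrix with rows $k^1,k^2$. The lattice $\mathcal M$ is primitive, so $\kk\Z^n=\Z^2$. The matrix $A=\kk B\kk^{\mathsf T}$ is positive definite, and $A_{12}=k^1_jk^2_jB_{jj}\neq0$.

Let $\rho>0$ be small and independent of $\mu$. We reduce by rotations on the level $\mathcal C=\sum_h\Lambda_h^*-\rho^2$, using the slice
\begin{equation*}
z=\Bigl(\sum_h\Lambda_h-\mathcal C-\rho^2|\widetilde w|^2\Bigr)^{1/2}v+\rho\widetilde w,\qquad\widetilde w\perp v,\quad|\widetilde w|<\tfrac34.
\end{equation*}
We identify $v^\perp$ with $\mathbb C^{n-1}$ by a real orthonormal basis. The component along $v$ is real, so it does not contribute to the symplectic form on the slice. The reduced equations are therefore \eqref{eq:ham}, with $F$ replaced by its restriction $F^\rho(\Lambda,\lambda,\widetilde w)$, and with $d\widetilde w/dt=-\ii\mu\rho^{-2}\bar\partial F^\rho$. Here and below, $\bar\partial$ is the derivative with respect to the conjugate of the variable in $\mathbb C^{n-1}$.

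Let $-U$ be the sum of the harmonics of $F^\rho(\Lambda^*,\cdot,\cdot)$ that belong to $\mathcal M$. It depends on $\lambda$ only through $\phi=\kk\lambda\in\T^2$, and $U(-\phi,\bar w)=U(\phi,w)$. The divisors $k\cdot\omega$, $k\notin\mathcal M$, have a polynomial lower bound. Hence
\begin{equation*}
\omega\cdot\partial_\lambda\chi=F^\rho(\Lambda^*,\cdot,\cdot)+U
\end{equation*}
has a smooth solution $\chi(\lambda,\widetilde w)$ with no harmonics in $\mathcal M$. It satisfies $\chi(-\lambda,\bar w)=-\chi(\lambda,w)$. Define
\begin{equation*}
\varepsilon=\sqrt\mu,\qquad\tau=\varepsilon t,\qquad I=-\varepsilon^{-1}(\Lambda-\Lambda^*+\mu\partial_\lambda\chi),\qquad w=\widetilde w+\ii\mu\rho^{-2}\bar\partial\chi.
\end{equation*}
For bounded $I$ we have $\dot\lambda=\omega+\varepsilon BI+O(\varepsilon^2)$. Differentiating the definitions, with a prime for $d/d\tau$, gives
\begin{equation}\label{eq:scaled}
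\lambda'=\frac\omega\varepsilon+BI+O(\varepsilon),\qquad I'=-\kk^{\mathsf T}\nabla_\phi U(\kk\lambda,w)+O(\varepsilon),\qquad w'=\ii\varepsilon\rho^{-2}\bar\partial U(\kk\lambda,w)+O(\varepsilon^2).
\end{equation}
For fixed $\rho$, the remainders are uniform in $C^2$ for bounded $I$ and $|w|\leq\frac12$. The change of variables respects the reflection in \eqref{eq:sym}. Thus the exact vector field $X$ in \eqref{eq:scaled} is reversible for $R(\lambda,I,w)=(-\lambda,I,\bar w)$, and \Cref{sec:criterion} applies with $d=4n-2$.

Drop the remainders and freeze $w$ at a real value $b\in\R^{n-1}$. Then $u=(\phi,\phi')$ solves
\begin{equation}\label{eq:frozen}
u'=Y(u,b):=\bigl(\phi',-A\nabla_\phi U(\phi,b)\bigr).
\end{equation}
This system is reversible for $R(\phi,\phi')=(-\phi,\phi')$. The main result of this section provides many symmetric orbits of \eqref{eq:frozen} along which $w$ has no net drift.

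\begin{proposition}\label{prop:frozen}
Fix a sufficiently small $\rho>0$. There exist $T_*\geq1$ and $c,C>0$ such that, for every $N\geq1$, there are $2^N$ pairs $(u_\iota,b_\iota)$ with the following properties. Each $u_\iota=(\phi_\iota,\phi_\iota')$ is a symmetric orbit of \eqref{eq:frozen} with $b=b_\iota$ and half-period $T=NT_*$, and $|b_\iota|\leq\frac14$, $|\phi'_\iota|\leq C$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The orbits $u_\iota$ have mutual uniform distances at least $c$.
\item $\int_0^T\partial_bU(\phi_\iota,b_\iota)\,d\tau=0$.
\item Let $\upsilon=(\upsilon_1,\upsilon_2)$ be admissible and $\beta\in\R^{n-1}$, with $\beta=0$ if $\upsilon$ is antiperiodic. With coefficients evaluated at $(u_\iota,b_\iota)$, suppose that
\begin{equation}\label{eq:lin1}
\|\upsilon'-D_uY\upsilon-D_bY\beta\|_1\leq r
\end{equation}
and, in the even case, that
\begin{equation}\label{eq:lin2}
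\Bigl|\int_{-T}^T\bigl(\partial_\phi\partial_bU\,\upsilon_1+\partial_b^2U\,\beta\bigr)d\tau\Bigr|\leq r.
\end{equation}
Then $\|\upsilon\|_\infty+|\beta|\leq CT^2r$.
\end{enumerate}
\end{proposition}

\subsection{A transverse homoclinic orbit}

The only harmonics in $U$ are multiples of $k^1,k^2,k^3$. At $\Lambda=\Lambda^*$ we have $z=\rho\,\mathbf z(w)$, where $\mathbf z(w)=\sqrt{1-|w|^2}\,v+w$. By \eqref{eq:LL} and \Cref{lem:sign},
\begin{equation}\label{eq:U}
\begin{split}
U(\phi,b)&=U_0(b)+\rho^{q_1}W_1(\phi_1,b,\rho)+\rho^{q_2}W_2(\phi,b,\rho),\\
U_0(b)&=\mathrm{const}+\rho^2\langle(S-g)b,b\rangle+O(\rho^4).
\end{split}
\end{equation}
The functions $W_1,W_2$ are analytic, including at $\rho=0$. At $b=0$ and $\rho=0$ they equal $c_1\cos\phi_1$ and $c_2\cos\phi_2$, where $c_h=-2\mathcal P_{k^h}(v)\neq0$. The system \eqref{eq:frozen} conserves
\begin{equation*}
\mathcal E(u,b)=\tfrac12\langle A^{-1}\phi',\phi'\rangle+U(\phi,b)-U_0(b).
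\end{equation*}

For $\sigma=(E,b)$, let $G_\sigma$ be the return map to $\{\phi_2=0\}$ on the level $\mathcal E=E$, in the coordinates $(\phi_1,\phi_1')$. We use it only on a region, specified in the next proof, where $\phi_2'>0$. It is reversed by $R_0(\phi_1,\phi_1')=(-\phi_1,\phi_1')$. For a point $o$ of the section, let $\Theta(o,\sigma)\in\R\times\R^{n-1}$ consist of the return time and the integral of $\partial_bU$ until the return.

\begin{lemma}\label{lem:melnikov}
For every sufficiently small $\rho>0$, there is $\sigma_0=(E_0,b_0)$, with $b_0=O(\rho)$, such that the following holds. For $\sigma$ near $\sigma_0$, the map $G_\sigma$ has a hyperbolic fixed point $P_0(\sigma)=R_0P_0(\sigma)$ with a transverse homoclinic point $P_1(\sigma)$. The map $\mathcal G(\sigma)=\Theta(P_0(\sigma),\sigma)$ satisfies
\begin{equation*}
\mathcal G(\sigma_0)=(T_0,0),\quad T_0>0,\qquad\det D\mathcal G(\sigma_0)\neq0.
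\end{equation*}
\end{lemma}

\begin{proof}
In this proof, a dot denotes the derivative in $s=\rho^{q_1/2}\tau$. Put $\widehat E=\rho^{-q_1}E$ and $\eta=\rho^{q_2-q_1}$, so that
\begin{equation*}
\ddot\phi=-A\nabla_\phi(W_1+\eta W_2).
\end{equation*}
We first treat $\rho,\eta,b$ as independent small parameters. Let $\kappa=A_{12}/A_{11}\neq0$. For $\eta=0$, there are two first integrals,
\begin{equation*}
h=\frac{\dot\phi_1^2}{2A_{11}}+W_1,\qquad\nu=\dot\phi_2-\kappa\dot\phi_1,\qquad\text{and}\qquad\widehat E=h+\frac{A_{11}\nu^2}{2\det A}.
\end{equation*}
The pendulum $h$ has a saddle at $\phi_1=0$ or $\pi$, and a separatrix loop on the cylinder. Let $\varphi(s)$, with $\dot\varphi>0$, be this separatrix at $\rho=0$, $b=0$. The function $\dot\varphi\,\ee^{\ii\kappa\varphi}$ is nonzero and decays exponentially, so its Fourier transform has isolated real zeros. Choose $\nu_0>|\kappa|\max\dot\varphi$ such that
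\begin{equation}\label{eq:ft}
\int_\R\dot\varphi(s)\,\ee^{\ii(\nu_0s+\kappa\varphi(s))}ds\neq0,
\end{equation}
and let $\widehat E_0$ be the energy of the separatrix with $\nu=\nu_0$.

Near this separatrix we have $\nu>0$ and $\dot\phi_2>0$. As in \cite{HM}, we solve the energy relation for $\nu$ and use $\phi_2$ as time. The result is a time-periodic system for $(\phi_1,\dot\phi_1)$ whose period map is $G_\sigma$, up to scaling. For $\eta=0$ it is autonomous with first integral $h$. The saddle continues to a hyperbolic fixed point, which is fixed by $R_0$ because it is locally unique.

The perturbed equations give $\dot h=-\eta\dot\phi_1(\partial_{\phi_1}+\kappa\partial_{\phi_2})W_2$. At $\rho=0$, $b=0$, $\widehat E=\widehat E_0$, the Melnikov function is therefore
\begin{equation*}
\theta\longmapsto\kappa c_2\int_\R\dot\varphi(s)\sin\bigl(\theta+\nu_0s+\kappa\varphi(s)\bigr)ds.
\end{equation*}
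By \eqref{eq:ft}, this is a nonzero sinusoid, so its zeros are simple. Melnikov's theorem \cite[Sections 4.5 and 4.8]{GH} gives a transverse homoclinic point for all small $\eta\neq0$, uniformly for $(\rho,b,\widehat E)$ near $(0,0,\widehat E_0)$.

Now let $\eta=\rho^{q_2-q_1}$. Let $\widehat T$ be the period in $s$ of the orbit through $P_0$, and let $V$ be the time average of $\rho^{-2}\partial_bU$ along it. By \eqref{eq:U} and $q_1\geq3$,
\begin{equation*}
\widehat T=\frac{2\pi}{\nu(\widehat E,b)}+O(\rho),\qquad V=2(S-g)b+O(\rho),
\end{equation*}
in $C^1$ with respect to $(\widehat E,b)$. Here $\nu(\widehat E,b)$ is the value of $\nu$ on the saddle orbit at $\rho=0$, and $\partial_{\widehat E}\nu\neq0$. Since $g$ is simple, $S-g$ is invertible on $v^\perp$. Hence $V(\widehat E_0,b_0)=0$ for some $b_0=O(\rho)$, and the Jacobian of $(\widehat T,V)$ is invertible there. Up to constant factors, $\mathcal G$ equals $(\widehat T,\widehat TV)$, and the lemma follows.
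\end{proof}

\subsection{Proof of Proposition~\ref{prop:frozen}}

We use the shadowing lemma in its standard form \cite{Palmer,KH}. Near a compact hyperbolic set, and uniformly for $C^1$-close maps, a pseudo-orbit with small errors $\eta$ lies within $C\eta$ of an orbit. This orbit is unique in a fixed neighborhood of the pseudo-orbit, and it has an exponential dichotomy with uniform constants. By the implicit function theorem in $\ell^\infty$, it depends smoothly on parameters.

\begin{proof}[Proof of \Cref{prop:frozen}\textnormal{(i)} and \textnormal{(ii)}]
The point $P_0$ and the orbits of $P_1$ and $R_0P_1$ form a compact hyperbolic set. Let $\mathcal B$ be a small closed ball about $\sigma_0$, let $\ell$ be a large integer, and put $L=2\ell N$. For $\iota=(\iota_0,\ldots,\iota_{N-1})\in\{0,1\}^N$, define $\widetilde o_0,\ldots,\widetilde o_{L-1}$ by concatenating the blocks
\begin{equation*}
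\bigl(G_\sigma^jP_{\iota_h}(\sigma)\bigr)_{-\ell\leq j<\ell},\qquad h=0,\ldots,N-1.
\end{equation*}
Replace $\widetilde o_0$ by $P_0$, put $\widetilde o_L=P_0$, and extend by $\widetilde o_{-j}=R_0\widetilde o_j$ and $\widetilde o_{j+2L}=\widetilde o_j$. This is a pseudo-orbit with errors $C\ee^{-c\ell}$. By uniqueness, its shadowing orbit $o_j(\sigma)$ has the same two symmetries. It defines a symmetric orbit $u_\iota(\tau;\sigma)$ of \eqref{eq:frozen}, whose half-period $T_\iota(\sigma)$ consists of $L$ returns. Put
\begin{equation*}
\mathcal G_\iota(\sigma)=\frac1L\sum_{j=0}^{L-1}\Theta(o_j(\sigma),\sigma)=\frac1L\Bigl(T_\iota(\sigma),\ \frac12\int_{-T_\iota(\sigma)}^{T_\iota(\sigma)}\partial_bU\,d\tau\Bigr),
\end{equation*}
where we used that $\partial_bU$ is even in $\phi$.

The mean of $|o_j-P_0|$ over a period is at most $C/\ell$. The bounded sequence $d_j=D_\sigma(o_j-P_0)$ satisfies $d_{j+1}=DG_\sigma(o_j)d_j+O(|o_j-P_0|)$. The exponential dichotomy gives
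\begin{equation*}
|d_j|\leq C\sum_{h\in\Z}\ee^{-c|j-h|}|o_h-P_0|.
\end{equation*}
Thus $|D_\sigma o_j|\leq C$, and the mean of $|d_j|$ is at most $C/\ell$. It follows that $\|\mathcal G_\iota-\mathcal G\|_{C^1(\mathcal B)}\leq C/\ell$, uniformly in $N$ and $\iota$.

Fix $\ell$ large. By \Cref{lem:melnikov} and the inverse function theorem, there is $\sigma_\iota=(E_\iota,b_\iota)$ in the interior of $\mathcal B$ with
\begin{equation}\label{eq:Giota}
\mathcal G_\iota(\sigma_\iota)=(T_0,0),\qquad\|D\mathcal G_\iota(\sigma_\iota)^{-1}\|\leq C.
\end{equation}
Put $u_\iota=u_\iota(\cdot;\sigma_\iota)$ and $T_*=2\ell T_0$. These orbits have half-period $T=NT_*$ and satisfy (ii).

All of them start at $\phi_2=0$, and $\phi_2'$ is bounded below. If two of them are uniformly close, their $j$th crossings of the section are close for every $j$. The crossing with index $2\ell h+\ell$ is near $P_{\iota_h}$, so the two words coincide. This proves (i).
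\end{proof}

\begin{proof}[Proof of \Cref{prop:frozen}\textnormal{(iii)}]
Write $u=u_\iota$. Since $\mathcal E$ is a first integral for every $b$, \eqref{eq:lin1} implies that $\mathfrak e=D_u\mathcal E\,\upsilon+D_b\mathcal E\,\beta$ satisfies $\|\mathfrak e'\|_1\leq Cr$. Let $\mathfrak e_0$ be its mean in the even case, and $0$ in the antiperiodic case. Then $\|\mathfrak e-\mathfrak e_0\|_\infty\leq Cr$. Define
\begin{equation*}
\widehat\sigma=(\mathfrak e_0,\beta),\qquad\upsilon_*(\tau)=D_\sigma u_\iota(\tau;\sigma_\iota)\widehat\sigma,\qquad\vartheta=DT_\iota(\sigma_\iota)\widehat\sigma.
\end{equation*}
All three vanish in the antiperiodic case. The function $\upsilon_*$ is even and satisfies
\begin{equation*}
\upsilon_*'=D_uY\upsilon_*+D_bY\beta,\qquad D_u\mathcal E\,\upsilon_*+D_b\mathcal E\,\beta=\mathfrak e_0.
\end{equation*}
The crossing points have bounded $\sigma$-derivatives, and the crossing times have $\sigma$-derivatives $O(T)$. Hence $|\upsilon_*|\leq CT|\widehat\sigma|$ on $[-T,T]$. Differentiating $u_\iota(T_\iota(\sigma);\sigma)=u_\iota(-T_\iota(\sigma);\sigma)$ gives
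\begin{equation*}
\upsilon_*(-T)-\upsilon_*(T)=2\vartheta\,u'(T).
\end{equation*}

Extend $\upsilon_*$ periodically from $(-T,T)$, and put
\begin{equation*}
\zeta=\upsilon-\upsilon_*-(\mathfrak e-\mathfrak e_0)\frac{\nabla_u\mathcal E}{|\nabla_u\mathcal E|^2}.
\end{equation*}
This function is admissible, of the same type as $\upsilon$, and tangent to the energy surface. Over one period,
\begin{equation*}
\zeta'-D_uY\zeta=-2\vartheta\,u'(T)\,\delta_T+f,\qquad\|f\|_1\leq CTr,
\end{equation*}
where $\delta_T$ is the unit atom at $T$ and $f$ is also tangent to the energy surface.

Along $u$, the tangent bundle of this surface has a uniformly hyperbolic invariant splitting $E^s\oplus E^u\oplus\R u'$. Write $\zeta=\zeta^s+\zeta^u+\theta u'$. The exponential dichotomy gives $|\zeta^s|+|\zeta^u|\leq CTr$, while $\|\theta'+2\vartheta\delta_T\|_1\leq CTr$.

In the antiperiodic case, this yields $\|\theta\|_\infty\leq CTr$. In the even case, periodicity of $\theta$ first gives $|\vartheta|\leq CTr$, and hence $\|\theta'\|_1\leq CTr$. Moreover, $\theta(-\tau)=-\theta(\tau)$, because $u'$ is odd and $R$ exchanges $E^s$ and $E^u$. In both cases,
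\begin{equation}\label{eq:zeta}
|\vartheta|+\|\upsilon-\upsilon_*\|_\infty\leq CTr.
\end{equation}

It remains to bound $\widehat\sigma$ in the even case. The derivative of $\int_{-T_\iota(\sigma)}^{T_\iota(\sigma)}\partial_bU\,d\tau$ in the direction $\widehat\sigma$ equals the integral in \eqref{eq:lin2} with $\upsilon_*$ in place of $\upsilon$, plus $O(|\vartheta|)$. By \eqref{eq:lin2} and \eqref{eq:zeta}, it is $O(T^2r)$. Since $L=T/T_0$, we obtain $|D\mathcal G_\iota(\sigma_\iota)\widehat\sigma|\leq CTr$. Then \eqref{eq:Giota} gives $|\widehat\sigma|\leq CTr$, and so $\|\upsilon_*\|_\infty\leq CT^2r$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Fix $\rho$ as in \Cref{prop:frozen}, so small that $|z|\leq2\rho$ implies $e_h\leq\delta$ for all $h$ and all $\Lambda$ near $\Lambda^*$. Constants may depend on $\rho$ and $a^*$, but not on $\varepsilon$, $N$, or $\iota$. Put
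\begin{equation*}
N=\lceil\varepsilon^{-1/12}\rceil,\qquad T=NT_*,\qquad J(\xi_\lambda,\xi_I,\xi_w)=(\xi_\lambda,\xi_I,\varepsilon^{-1}\xi_w).
\end{equation*}
By \eqref{eq:scaled}, $|JDX|+|JD^2X|\leq C$ for bounded $I$ and $|w|\leq\frac12$. The large term $\omega/\varepsilon$ is constant and does not enter these bounds.

\subsection{Consistency and stability estimates}

\begin{lemma}\label{lem:lift}
For all sufficiently small $\varepsilon$, each pair $(u_\iota,b_\iota)$ gives a continuous symmetric loop $y_\iota=(\lambda,I,w)$ of half-period $T$ with
\begin{equation*}
(\kk\lambda,\kk BI)=u_\iota,\qquad|I|\leq C,\qquad|w-b_\iota|\leq C\varepsilon T.
\end{equation*}
For every admissible $\xi$,
\begin{equation}\label{eq:consistency}
\|J(y_\iota'-X(y_\iota))\|_1\leq C\varepsilon T^2,\qquad\|\xi\|_\infty\leq CT^4\|J\cL_{y_\iota}\xi\|_1.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $\iota$ and lift $\phi$ to $\R^2$. Then $\phi(0),\phi(T)\in\pi\Z^2$, and
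\begin{equation*}
\phi(-\tau)=2\phi(0)-\phi(\tau),\qquad\phi(2T-\tau)=2\phi(T)-\phi(\tau).
\end{equation*}
Since $\kk\Z^n=\Z^2$, there is $\lambda^0\in\pi\Z^n$ with $\kk\lambda^0=\phi(0)$. For $\Omega\in\ker\kk$, define
\begin{equation*}
\begin{split}
\lambda(\tau)&=\lambda^0+B\kk^{\mathsf T}A^{-1}\bigl(\phi(\tau)-\phi(0)\bigr)+\Omega\tau,\qquad I=B^{-1}\Bigl(\lambda'-\frac\omega\varepsilon\Bigr),\\
w(\tau)&=b+\ii\varepsilon\rho^{-2}\int_0^\tau\bar\partial U(\phi(s),b)\,ds.
\end{split}
\end{equation*}
The set $\{\lambda\in\pi\Z^n:\kk\lambda=\phi(T)\}$ is a translate of a fixed lattice of full rank in $\ker\kk$. Since $\omega\in\ker\kk$, we can choose $\Omega=\omega/\varepsilon+O(T^{-1})$ such that $\lambda(T)\in\pi\Z^n$. Then $I$ is bounded, and $(\lambda,I)$ is symmetric and $2T$-periodic on $\T^n\times\R^n$.

Next, $\bar\partial U(-\phi,b)$ is the conjugate of $\bar\partial U(\phi,b)$, and $\Re\,\bar\partial U=\frac12\partial_bU$. Hence $w(-\tau)=\overline{w(\tau)}$, and $w$ is $2T$-periodic by \Cref{prop:frozen}(ii). By \eqref{eq:frozen}, $I'=-\kk^{\mathsf T}\nabla_\phi U(\phi,b)$. Comparison with \eqref{eq:scaled} gives $|J(y'-X(y))|\leq C\varepsilon T$, which proves the first estimate in \eqref{eq:consistency}.

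For the second, put $r=\|J\cL_y\xi\|_1+\varepsilon T^2\|\xi\|_\infty$. The $w$-component of the linearized equation gives $\|\xi_w'\|_1\leq Cr/T$. In the even case, $\Im\xi_w$ changes sign under $\tau\mapsto-\tau$. Thus $\xi_w=\beta+O(r/T)$ with a constant $\beta\in\R^{n-1}$, and we may take $\beta=0$ in the antiperiodic case.

On the right-hand sides of the linearized equations, weighted by $J$, replace $\xi_w$ by $\beta$ and $w$ by $b$, and drop the remainders of \eqref{eq:scaled}. The error is at most $Cr$ in $\|\cdot\|_1$. We obtain
\begin{equation}\label{eq:linfull}
\|\xi_\lambda'-B\xi_I\|_1+\bigl\|\xi_I'+\kk^{\mathsf T}\bigl(\partial_\phi^2U\,\kk\xi_\lambda+\partial_b\nabla_\phi U\,\beta\bigr)\bigr\|_1\leq Cr.
\end{equation}
Thus $\upsilon=(\kk\xi_\lambda,\kk B\xi_I)$ satisfies \eqref{eq:lin1} with $Cr$ in place of $r$. In the even case, integration of the imaginary part of the weighted $w$-equation over a period gives \eqref{eq:lin2}, again with $Cr$. By \Cref{prop:frozen}(iii),
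\begin{equation*}
\|\kk\xi_\lambda\|_\infty+|\beta|\leq CT^2r.
\end{equation*}

Now \eqref{eq:linfull} gives $\|\xi_I'\|_1\leq CT^3r$. Either $\xi_I$ is antiperiodic, or $\xi_\lambda$ is periodic and \eqref{eq:linfull} gives $|\int_{-T}^T\xi_I\,d\tau|\leq Cr$. In both cases $\|\xi_I\|_\infty\leq CT^3r$, and then $\|\xi_\lambda'\|_1\leq CT^4r$. The function $\xi_\lambda$ is antiperiodic or satisfies $\xi_\lambda(-\tau)=-\xi_\lambda(\tau)$, so it is bounded by its variation. Altogether,
\begin{equation*}
\|\xi\|_\infty\leq CT^4\|J\cL_y\xi\|_1+C\varepsilon T^6\|\xi\|_\infty.
\end{equation*}
The last term is absorbed, since $\varepsilon T^6\to0$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in \Cref{thm:main}]
Apply \Cref{lem:newton} to $y_\iota$, with $K=CT^4$ and $\eta=C\varepsilon T^2$ from \eqref{eq:consistency}. Its smallness condition holds because $\varepsilon T^{11}\to0$. We obtain exact symmetric orbits $x_\iota$ of \eqref{eq:scaled} with $\|x_\iota-y_\iota\|_\infty\leq C\varepsilon T^6$. They are distinct by \Cref{prop:frozen}(i). They are $CT^4\varepsilon^{-1}$-regular, and hence $\varepsilon^{-2}$-regular, for small $\varepsilon$.

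These $2^N$ orbits lie in a fixed compact set $\mathcal Q=\{|I|\leq C,\ |w|\leq\frac13\}$. \Cref{prop:criterion} applies with $K=\varepsilon^{-2}$ and with some $\Gamma\geq6$ independent of $\varepsilon$. It gives a compact invariant set $\Sigma$ of \eqref{eq:scaled}, with bounded $I$ and $|w|\leq\frac12$, whose entropy in the time $\tau$ is at least
\begin{equation*}
\frac{N\log2-2C_d\log(1/\varepsilon)}{NT_*}\geq\frac{\log2}{2T_*}
\end{equation*}
for all sufficiently small $\varepsilon$. In the time $t=\tau/\varepsilon$, the entropy is multiplied by $\varepsilon=\sqrt\mu$.

The preimage of $\Sigma$ under the reduction by rotations is a compact invariant set of coplanar motions of \eqref{eq:H}. It has $\Sigma$ as a factor, so its entropy is at least as large. On this set, $\Lambda=\Lambda^*+O(\varepsilon)$ and $|z|=\rho+O(\varepsilon)$. It is therefore contained in $\Sigma_{\mu,\delta}$ for small $\mu$.
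\end{proof}

\section{Sharpness and Lyapunov exponents}\label{sec:sharp}

No motion that stays in $\mathcal D_\delta$ has a larger order of exponential instability.

\begin{proof}[Proof of the upper bound in \Cref{thm:main}]
Near $\mathcal D_\delta$, use the spatial Poincar\'e variables. The equations retain the form \eqref{eq:ham}, now with $z\in\mathbb C^{2n}$, and $F$ is analytic and independent of $\mu$. A solution of the variational equation satisfies
\begin{equation*}
|\dot\xi_\lambda|\leq C|\xi_\Lambda|+C\mu|\xi|,\qquad|\dot\xi_\Lambda|+|\dot\xi_z|\leq C\mu|\xi|.
\end{equation*}
Hence the norm $|\xi_\lambda|+\mu^{-1/2}|\xi_\Lambda|+|\xi_z|$ grows at most like $\exp(C\sqrt\mu\,|t|)$. Every Lyapunov exponent on $\Sigma_{\mu,\delta}$ is thus at most $C\sqrt\mu$. By Ruelle's inequality \cite{Ruelle}, the entropy of an ergodic measure is at most the sum of its positive exponents. The variational principle gives $\htop(\Sigma_{\mu,\delta})\leq6nC\sqrt\mu$.
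\end{proof}

\begin{corollary}\label{cor:lyap}
Under the hypotheses of \Cref{thm:main}, for every sufficiently small $\mu$ there is an ergodic invariant probability measure on $\Sigma_{\mu,\delta}$ whose entropy and largest Lyapunov exponent both lie between two fixed positive multiples of $\sqrt\mu$. It is supported on one level set of the energy and the angular momentum.
\end{corollary}

\begin{proof}
By \eqref{eq:main} and the variational principle, some ergodic measure has entropy at least $\frac c2\sqrt\mu$. Ruelle's inequality bounds its largest exponent from below, and the preceding proof gives the upper bounds. Continuous first integrals are constant on the support of an ergodic measure.
\end{proof}

\begin{remark}
The hypothesis $n\geq3$ provides two independent resonances, and we claim no lower bound for two planets. The measure in \Cref{cor:lyap} may be singular, so the result does not assert chaos on a set of positive Lebesgue measure. The threshold $\mu_0$ is not estimated, and no conclusion is drawn for the actual masses of the Solar System.
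\end{remark}

\section{Conclusion}

Three or more sufficiently light planets admit chaotic motions, confined for all time, near any prescribed system of distinct prograde circular orbits in a plane. The entropy of the confined motions has exact order $\sqrt\mu$. The passage from the averaged equations to Newton's equations uses only reversibility and polynomial bounds for a linearized boundary value problem on one time interval. It would be of interest to determine the order of the entropy for two planets, and the dependence of the constants in \eqref{eq:main} on $n$ and $\delta$.

\end{document}
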